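\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{thmB}{Theorem~B}
\newtheorem*{thmC}{Theorem~C}
\newtheorem{df}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\af}{\mathbb{A}}
\newcommand{\bb}{\mathbb{B}}
\newcommand{\ox}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[The rate of equidistribution of periodic points]
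{The rate of equidistribution of periodic points for cohomologically hyperbolic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quantitative equidistribution theorem, at every place, for the periodic points of a cohomologically hyperbolic rational map $f$ over a number field. No genericity is assumed: every Galois stable set $F$ of isolated points of period $n$ lies within $e^{o(n)}(\Lambda^n/\#F)^{1/2}$ of an invariant measure $\mu_{f,v}$, where $\Lambda$ is given explicitly by the dynamical degrees. In general neither $\Lambda$ nor the exponent $1/2$ can be improved. For regular polynomial automorphisms, $\mu_{f,v}$ is the measure in Lee's equidistribution theorem.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth, geometrically irreducible projective variety of dimension $N\geq1$ over a number field $K$, with a fixed projective embedding. Let $f:X\dashrightarrow X$ be a dominant rational map over $K$, with dynamical degrees $\lambda_0=1,\lambda_1,\dots,\lambda_N$. We call $f$ \emph{cohomologically hyperbolic} if one of them, $\lambda=\lambda_p$, exceeds all the others. Examples are regular polynomial automorphisms of $\af^N$, polarized endomorphisms, and birational surface maps with $\lambda_1>1$.

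Lee \cite{Le} proved that, for a regular polynomial automorphism, the Galois orbits of a generic sequence of periodic points equidistribute at every place. We treat all cohomologically hyperbolic maps, replace genericity by a count of points, and obtain the optimal rate. Put
\[
\alpha=\log\frac{\lambda_p}{\lambda_{p-1}},\qquad
\beta=\log\frac{\lambda_p}{\lambda_{p+1}},\qquad
\gamma=\Bigl(\frac1\alpha+\frac1\beta\Bigr)^{-1},\qquad
\Lambda=\lambda e^{-\gamma},
\]
with $\beta=\infty$ if $p=N$. Among the points whose orbit avoids the indeterminacy locus, let $\Per_n(f)\subset X(\ov K)$ be the set of isolated solutions of $f^n(x)=x$. Let $\delta_F$ be the uniform probability measure on a finite set $F$. We compare measures on the analytic space $X_v$ by a distance $\dist_v$, defined in Subsection~2.2. At an archimedean place it is the Wasserstein distance.

\begin{thmA}
Let $f$ be cohomologically hyperbolic. There are $f$-invariant probability measures $\mu_{f,v}$ on $X_v$, for $v\in M_K$, with the following property. For every $\eps>0$ there is a constant $C$ such that
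\[
\dist_v(\delta_F,\mu_{f,v})\leq C e^{\eps n}\Bigl(\frac{\Lambda^n}{\#F}\Bigr)^{1/2}
\]
for all $v$, all $n$ and all nonempty Galois stable sets $F\subset\Per_n(f)$. Moreover, for all $v$ and all large $n$,
\[
\dist_v\bigl(\delta_{\Per_n(f)},\mu_{f,v}\bigr)\leq Ce^{-(\gamma/2-\eps)n}.
\]
\end{thmA}

The examples in Section~7 show that the threshold $\Lambda$, the exponent $1/2$ and the rate $\gamma/2$ are best possible in general. For a regular automorphism of $\af^N$ we have $\Lambda=\lambda^{1-1/N}$, and $e^{\eps n}$ can be replaced by $\sqrt n$.

Theorem~A carries the estimate of Favre and Rivera-Letelier \cite{FR} for periodic points on $\pp^1$ to higher dimension. Over $\cc$, the equidistribution of $\Per_n(f)$ for regular automorphisms is due to Bedford, Lyubich and Smillie \cite{BLS} and to Dinh and Sibony \cite{DS}. De Th\'elin, Dinh and Kaufmann \cite{DDK1,DDK2} obtained rates for complex endomorphisms of $\pp^N$ and H\'enon maps. Luo and Zhou \cite{LZ} gave a criterion, without a rate, for meromorphic maps. The closest arithmetic result is that of Gauthier and Vigny \cite{GV}. It extends Lee's theorem, at archimedean places and without a rate, to birational maps of $\pp^N$ that satisfy a height inequality and conditions on the indeterminacy loci.

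The next theorem makes genericity effective, and its bound does not involve the period. Let $\Gamma_x$ be the Galois orbit of $x$, and let $D(x)$ be the least degree of a hypersurface over $K$ that contains $x$ but not $X$. Put
\[
\kappa=\max\Bigl(\frac{\log\lambda_{N-1}}{\beta},\ \frac{\log\lambda_N}{\beta}+\frac{\log\lambda_1}{\alpha}\Bigr).
\]
In the three classes of examples above, $\kappa=1$.

\begin{thmB}
Let $f$ be cohomologically hyperbolic. There is a dense Zariski open set $U\subset X$ such that the cycles contained in $U$ are Zariski dense, and
\[
\dist_v(\delta_{\Gamma_x},\mu_{f,v})\leq C_\eps\,D(x)^{-\frac1{2\kappa}+\eps}
\]
for every $\eps>0$, every $v\in M_K$ and every point $x$ of such a cycle. For a regular polynomial automorphism one can take $U=\af^N$.
\end{thmB}

A sequence of such points is generic exactly when $D(x_m)\to\infty$, so Theorem~B contains Lee's theorem. For polarized endomorphisms, an effective theorem of this type is due to Yap \cite{Ya}.

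Genericity cannot simply be deleted from Lee's theorem. A reversible H\'enon map can have infinitely many periodic points on a curve \cite{DF}, and Gauthier and Zhang \cite{GZ} showed that reversibility is the only cause of this. For whole cycles on a surface, however, there is a uniform bound, which is again sharp.

\begin{thmC}
Let $f$ be a birational map of a surface with $\lambda_1>1$, and let $U$ be as in Theorem~B. Then
\[
\dist_v(\delta_F,\mu_{f,v})\leq \frac{C}{\log\#F}
\]
for every $v\in M_K$ and every finite Galois stable set $F\subset U(\ov K)$ with $f(F)=F$ and $\#F\geq2$.
\end{thmC}

Our optimality statements concern archimedean places and Lipschitz test functions. We do not determine the best rate for smoother functions or at finite places, nor the best exponent in Theorem~B when $\kappa>1$.

The proofs use no canonical height. We work on the variety of orbit segments $(x_{-a},\dots,x_b)$, where the polarization at the two ends is exponentially larger than the one at time $0$. This is the mechanism of Xie's recursive inequalities \cite{X}. There we apply the variational method of Szpiro, Ullmo and Zhang \cite{SUZ} and Yuan \cite{Y}. The idea of letting the line bundle vary, while comparing it with a fixed one, comes from K\"uhne \cite{Ku}, Gauthier \cite{G}, and Balla\"y and Sombra \cite{BS}. The method produces a small section, and genericity is normally needed to avoid its zeros. We instead differentiate the section at each periodic point, and bound the sum of the orders of vanishing by B\'ezout's theorem.

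\section{Preliminaries}

From now on $f$ is cohomologically hyperbolic. The letter $C$ denotes constants that may change from line to line. They never depend on $n$ or $v$.

\subsection{Notations} We use the following symbols.

\medskip
\begin{tabular}{l@{\quad}l}
$M_K$ & the places of $K$; $|\cdot|_v$ extends a standard absolute value of $\qq$\\
$w_v$ & the weight $[K_v:\qq_v]/[K:\qq]$, which is at least $1/[K:\qq]$\\
$I(f)$ & the indeterminacy locus of $f$\\
$\ov L$ & $L=\ox_X(1)$ with the standard metrics, Fubini--Study at infinity\\
$h$ & the height attached to $\ov L$, so that $h\geq 0$\\
$\deg_j(f^n)$ & the number $(f^n)^*L^j\cdot L^{N-j}$, computed on the graph of $f^n$
\end{tabular}
\medskip

The numbers $\lambda_j=\lim\deg_j(f^n)^{1/n}$ form a log-concave sequence. Hence they increase for $j\leq p$ and decrease for $j\geq p$.

\subsection{The distance between measures}

If $v$ is archimedean, let $X_v=X(\cc)$ and let $\T_v$ be the set of functions that are $1$-Lipschitz for the chordal metric. When $v$ is real our measures are invariant under complex conjugation, and we use only invariant functions.

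If $v$ is nonarchimedean, let $X_v$ be the Berkovich space of $X$ over $K_v$. Measures on it are the same as Galois invariant measures on the Berkovich space over $\cc_v$. Let $\T_v$ consist of the functions $\pm\varphi$, where $\varphi$ is a model function with values in $[0,1]$, $\varphi$ is $1$-Lipschitz on $X(\cc_v)$ for the chordal metric, and $\|\cdot\|_ve^{-\varphi}$ is a semipositive metric on $L$. Every model function is Lipschitz and is a multiple of a difference of two semipositive ones. So $\T_v$ spans the model functions, which are dense in the continuous functions (see \cite[\S3]{Y}).

For probability measures we put, in both cases,
\[
\dist_v(\mu,\nu)=\sup_{\varphi\in\T_v}\int\varphi\,d(\mu-\nu)\leq1.
\]
Convergence for $\dist_v$ implies weak convergence.

\subsection{Inequalities between intersection numbers}

Let $A,B,P_i$ be nef line bundles on a projective variety of dimension $N$, with $B$ big. We use three standard facts.
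\begin{itemize}
\item Siu \cite[Theorem 2.2.15]{La}: $B-A$ is big if $B^N>N\,B^{N-1}\cdot A$.
\item Khovanskii--Teissier \cite[\S1.6]{La}: $(B+A)^N\leq B^N(1+B^{N-1}\cdot A/B^N)^N$.
\item The reverse inequality \cite[\S3]{Da}: with $c_N$ depending only on $N$,
\end{itemize}
\begin{equation}\label{rKT}
(B^N)(A^j\cdot P_1\cdots P_{N-j})\leq c_N\,(A^j\cdot B^{N-j})(B^j\cdot P_1\cdots P_{N-j}).
\end{equation}

Our metrized $\qq$-line bundles come from models over $\ox_K$ and have continuous metrics at infinity. We divide arithmetic intersection numbers by $[K:\qq]$. A bundle $\ov A$ is \emph{nef} if its metrics are semipositive and $h_{\ov A}\geq0$. Intersection numbers of nef bundles are nonnegative. We write $\ov A+c$ for $\ov A$ with its archimedean metrics multiplied by $e^{-c}$, which adds $c$ to all heights. For a function $\varphi$ on $X_v$, let $\ov\ox(\varphi)$ be the trivial bundle with $\|1\|_v=e^{-\varphi}$. Its height at $x$ is $w_v\int\varphi\,d\delta_{\Gamma_x}$.

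A section is \emph{small} if its supremum norm is at most $1$ at every place. We call $\ov A$ \emph{effective} if a positive multiple has a nonzero small section. A sum of effective bundles is effective.

\begin{thm}[Yuan {\cite[Theorem 2.2]{Y}}]\label{Yuan}
Let $\ov A,\ov B$ be nef on a projective variety of dimension $N$ over $K$. If $\ov A^{N+1}>(N+1)\ov A^N\cdot\ov B$, then $\ov A-\ov B$ is effective.
\end{thm}

The nef case reduces to the ample case of \cite{Y} by smoothing the metrics and adding a small ample bundle to both $\ov A$ and $\ov B$. Taking $\ov B$ constant gives a special case. If $A$ is big and $\ov A$ is nef up to a constant, then
\begin{equation}\label{HS}
\ov A-c\ \text{ is effective for every }\ c<\frac{\ov A^{N+1}}{(N+1)A^N}.
\end{equation}

\section{Varieties of orbit segments}

Let $a,b\geq0$ and $n=a+b\geq1$. An \emph{orbit segment} is a tuple $y=(x_{-a},\dots,x_b)$ with $x_i\notin I(f)$ and $x_{i+1}=f(x_i)$ for $i<b$. The first coordinate identifies the set of segments with an open subset of $X$. Let $Y_{a,b}$ be a resolution of its closure in $X^{n+1}$ that is an isomorphism over this set. Let $\pi_i:Y_{a,b}\to X$ be the projections, which are generically finite. Put
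\[
\ov L_i=\pi_i^*\ov L,\qquad \ov M=\ov L_{-a}+\ov L_b,\qquad V=M^N,\qquad W=M^{N-1}\cdot L_0 .
\]

\begin{lem}\label{degrees}
We have $V=\lambda^ne^{o(n)}$ and
\[
1\leq W\leq C\max_{0\leq j<N}\deg_j(f^b)\deg_{j+1}(f^a)\leq\lambda^ne^{-\min(\alpha b,\beta a)+o(n)},
\]
where the term $\beta a$ is omitted if $p=N$.
\end{lem}
\begin{proof}
We have $V=\sum_j\binom Nj\deg_j(f^n)$, and $W\geq\deg_1(f^a)\geq 1$. By \eqref{rKT} with $A=L_b$ and $B=L_0$,
\[
L_b^j\cdot L_0\cdot L_{-a}^{N-1-j}\leq c_N\frac{L_b^j\cdot L_0^{N-j}}{L_0^N}\,L_0^{j+1}\cdot L_{-a}^{N-1-j}
=\frac{c_N}{L^N}\deg_j(f^b)\deg_{j+1}(f^a).
\]
Finally, $\lambda_j^b\lambda_{j+1}^a$ is at most $\lambda^ne^{-\alpha b}$ if $j<p$, and at most $\lambda^ne^{-\beta a}$ if $j\geq p$.
\end{proof}

\begin{df}
A dense open set $U\subset X\setminus I(f)$ is \emph{admissible} if $f$ is \'etale on $U$ and, for some $k$, a positive multiple of $L_{-k}+L_k-3L_0$ has a section on $Y_{k,k}$ that vanishes at no segment contained in $U$.
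\end{df}

By Lemma~\ref{degrees} and Siu's inequality, $L_{-k}+L_k-3L_0$ is big for large $k$. The image of a divisor under $\pi_0$ is a proper closed subset of $X$, so admissible sets exist. \emph{We fix an admissible set $U$.}

In the next lemma, the height bound is due to Matsuzawa and Sano \cite{MS}. The density is due to Xie \cite{X}, with a lifting argument that goes back to Fakhruddin \cite{Fa}. We include the short proofs.

\begin{lem}\label{dense}
The points of the cycles contained in $U$ have height at most a constant $H_0$. Every dense open set $U'\subset U$ contains a cycle.
\end{lem}
\begin{proof}
Segments in $U$ satisfy $h(x_{-k})+h(x_k)\geq3h(x_0)-H_0$ for some constant $H_0$. Apply this at a point of largest height in the cycle.

We may assume that $U'$ is defined over $K$. Spread out all the data and reduce modulo a large prime. Hrushovski's theorem \cite[Theorem 0.1]{Va} states that an irreducible correspondence that dominates both factors meets the graph of every high power of Frobenius. So there is a point $\bar x$ in the reduction of $U'$ with $f(\bar x)=\mathrm{Fr}^e(\bar x)$. As $f$ commutes with Frobenius, $\bar x$ is periodic, say of period $n$, and its cycle lies in $U'$.

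Suppose that $\bar x$ lies on a curve of fixed points of $f^n$ in the special fibre. The degrees $d_i$ of $(f^i)^*L$ on this curve are positive and $n$-periodic, and admissibility gives $d_{i-k}+d_{i+k}\geq3d_i$. Summing over a period gives a contradiction, so $\bar x$ is isolated in the special fibre. The fixed scheme of $f^n$ is locally defined by $N$ equations in a regular scheme of dimension $N+1$. It therefore has a horizontal component through $\bar x$, which gives the required cycle.
\end{proof}

For the rest of the paper we attach to $n$ the integers
\[
a=\lfloor n\gamma/\beta\rfloor,\qquad b=n-a=n\gamma/\alpha+O(1).
\]
We write $Y_n,V_n,W_n$ for the corresponding objects, and $\sigma=\sigma_n=W_n/V_n$. By Lemma~\ref{degrees},
\begin{equation}\label{sizes}
W_n\leq\Lambda^ne^{o(n)},\qquad e^{-Cn}\leq\sigma_n\leq e^{-\gamma n+o(n)}.
\end{equation}
A periodic point $x$ determines a segment $y(x)\in Y_n$ that runs through its cycle and has $x_0=x$. Note that $f$ permutes $\Per_n(f)$.

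\begin{lem}\label{bezout}
We have $\#\Per_n(f)\leq V_n$. For every effective $\qq$-divisor $E$ on $Y_n$,
\[
\sum_{x\in\Per_n(f)}\mult_{y(x)}E\leq E\cdot M^{N-1}.
\]
\end{lem}
\begin{proof}
The locus $\{\pi_{-a}=\pi_b\}$ is cut out by sections of $M$, namely the $2\times2$ minors in the homogeneous coordinates. The points $y(x)$ are isolated in it. We show by induction on $d$ that $\sum_x\mult_{y(x)}Z\leq Z\cdot M^d$ for every irreducible subvariety $Z$ of dimension $d$.

This is clear if $d=0$, and also if $Z$ contains no $y(x)$, since $M$ is nef. Otherwise one of the minors does not vanish identically on $Z$. Its divisor on $Z$ is an effective cycle of degree $Z\cdot M^d$. Its multiplicity at each $y(x)$ is at least that of $Z$ \cite[\S12.4]{Fu}. Apply the induction hypothesis to its components.
\end{proof}

\section{Construction of small sections}

Define probability measures on $X_v$ by
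\[
\mu_{n,v}=V_n^{-1}\,\pi_{0*}\,c_1(\ov M)_v^N .
\]

\begin{prop}\label{small}
There is a constant $C_0$ with the following property. For all $n$, $v$, $\varphi\in\T_v$ and all integers $t$ with $1\leq t\leq 1/(2N\sigma_n)$, the bundle
\[
\ov Q=2\ov M+\ov\ox(t\varphi\circ\pi_0)-tw_v\int\varphi\,d\mu_{n,v}+C_0(1+t^2\sigma_n)
\]
on $Y_n$ is effective.
\end{prop}

\subsection{Nonarchimedean places}

Write $\ov\ox(\varphi\circ\pi_0)=\ov B_1-\ov B_2$, where one $\ov B_i$ is $\ov L_0$ and the other is $\ov L_0+\ov\ox(|\varphi|\circ\pi_0)$. Both are nef. Put $\ell_i=\ov M^N\cdot\ov B_i/V_n\geq0$, so that $\ell_1-\ell_2=w_v\int\varphi\,d\mu_{n,v}$. We have
\[
(\ov M+t\ov B_i)^{N+1}\geq(N+1)t\ell_iV_n,\qquad (M+tL_0)^N\leq(1+t\sigma)^NV_n.
\]
Hence, by \eqref{HS},
\begin{equation}\label{plus}
\ov M+t\ov B_i-t\ell_i(1-Nt\sigma)+1\quad\text{is effective.}
\end{equation}
For $c>0$ we have $(\ov M+c)^{N+1}\geq(N+1)cV_n$ and $(\ov M+c)^N\cdot t\ov B_i=(t\ell_i+Nct\sigma)V_n$. So Theorem~\ref{Yuan} applies as soon as $c(1-Nt\sigma)>t\ell_i$. Since $Nt\sigma\leq1/2$,
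\begin{equation}\label{minus}
\ov M-t\ov B_i+t\ell_i(1+2Nt\sigma)+1\quad\text{is effective.}
\end{equation}

An effective bundle has nonnegative height outside a divisor. Evaluate \eqref{plus} with $t=1$ at a periodic segment given by Lemma~\ref{dense}. This yields $\ell_i/2\leq3H_0+2$. Now add \eqref{plus} for $i=1$ and \eqref{minus} for $i=2$. This proves Proposition~\ref{small} for nonarchimedean $v$. \qed

\subsection{Archimedean places}

Here $\varphi$ is only Lipschitz, and we use envelopes and the Monge--Amp\`ere energy, as in \cite{BB,BBGZ}. Choose an ample metrized bundle $\ov H$ on $Y_n$ with positive curvature. Put $\ov A=\ov M+\eta\ov H$, where $\eta>0$ is rational and sufficiently small in terms of $n$. The curvature $\Omega$ of $\ov A$ at $v$ is a K\"ahler form. For a continuous $\Omega$-plurisubharmonic ($\Omega$-psh) function $u$, put
\[
\Omega_u=\Omega+dd^cu,\qquad \E(u)=\frac1{(N+1)A^N}\sum_{j=0}^N\int u\,\Omega_u^j\wedge\Omega^{N-j}.
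\]
The \emph{envelope} of a continuous function $\psi$ is the largest $\Omega$-psh function $u\leq\psi$. It is continuous, and $u=\psi$ almost everywhere for $\Omega_u^N$ (see \cite{BB}).

\begin{lem}\label{energy}
Let $u$ be the envelope of a continuous function $\psi$.
\begin{enumerate}
\item The bundle $2\ov M+\ov\ox(u)-w_v\E(u)+2$ is effective.
\item We have $A^N\E(u)\geq\int\psi\,\Omega_u^N$.
\item If $\psi=t\varphi\circ\pi_0$ with $\varphi\in\T_v$ and $0\leq t\leq1/\sigma$, then
\[
\E(u)\geq t\int\varphi\,d\mu_{n,v}-C(1+t^2\sigma).
\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) We have $(\ov A+\ov\ox(u))^{N+1}=\ov A^{N+1}+(N+1)A^Nw_v\E(u)$. So $\ov A+\ov\ox(u)-w_v\E(u)+1$ is effective by \eqref{HS}. For small $\eta$, the bundle $\ov M+1-\eta\ov H$ is effective by Theorem~\ref{Yuan}. Add the two.

(2) Put $T=\sum_{j<N}\Omega_u^j\wedge\Omega^{N-1-j}$ and $J=\int du\wedge d^cu\wedge T\geq0$. Integration by parts shows that $\int u\,\Omega_u^j\wedge\Omega^{N-j}$ decreases with $j$, and that its first and last values differ by $J$. Hence
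\begin{equation}\label{EJ}
A^N\E(u)\geq\int u\,\Omega_u^N+\frac J{N+1}=\int\psi\,\Omega_u^N+\frac J{N+1}.
\end{equation}

(3) By uniform approximation we may assume that $\varphi$ is smooth, with gradient bounded by a fixed constant. Then $d\psi\wedge d^c\psi\leq Ct^2c_1(\ov L_0)_v$. The Cauchy--Schwarz inequality gives
\[
\Bigl|\int\psi\,(\Omega_u^N-\Omega^N)\Bigr|=\Bigl|\int d\psi\wedge d^cu\wedge T\Bigr|\leq Ct\,(A^{N-1}\cdot L_0)^{1/2}J^{1/2}.
\]
Insert this in \eqref{EJ} and minimize over $J$. We get $A^N\E(u)\geq\int\psi\,\Omega^N-Ct^2A^{N-1}\cdot L_0$. As $\eta\to0$, the ratio $A^{N-1}\cdot L_0/A^N$ tends to $\sigma$, and $\pi_{0*}\Omega^N/A^N$ tends to $\mu_{n,v}$ in total variation.
\end{proof}

Since $u\leq\psi$, the bundle $\ov\ox(\psi-u)$ is effective. So (1) and (3) prove Proposition~\ref{small} for archimedean $v$. \qed

\section{Equidistribution with a rate}

For a segment $y\in Y_n(\ov K)$, put $H(y)=\sum_{i=-a}^b(1+h(x_i))$. The next lemma is the Cauchy--Liouville estimate of transcendence theory, carried out along an orbit.

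\begin{lem}\label{liouville}
Let $\ov Q$ be as in Proposition~\ref{small}, and let $s$ be a nonzero small section of $r\ov Q$. If $s$ vanishes to order exactly $j\geq0$ at a segment $y$ contained in $U$, then
\[
h_{\ov Q}(y)\geq-5-C\,\frac jr\,H(y).
\]
\end{lem}
\begin{proof}
Cover $U$ by finitely many affine open sets $O$, each with an \'etale map $z_O:O\to\af^N$ and a nowhere vanishing homogeneous coordinate $e_O$. Fix generators for the coordinate rings of the affine varieties $O$ and $O\cap f^{-1}(O')$. Choose such a set $O_i\ni x_i$, with data $z_i,e_i$, and let $\tau_i$ be the formal inverse of $z_i-z_i(x_i)$ at $x_i$.

Let $\nu$ run over the places of a field of definition of $y$, with weights $w_\nu$. Let $\|x_i\|_\nu$ be the maximum of $1$ and the absolute values at $x_i$ of the generators for $O_i\cap f^{-1}(O_{i+1})$, or for $O_b$ if $i=b$. The generators are fixed rational functions that are regular at $x_i$, so $\sum_\nu w_\nu\log\|x_i\|_\nu\leq C(1+h(x_i))$.

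The Jacobian minors expressing that $z_i$ is \'etale generate the unit ideal. So one of them is bounded below at $x_i$ by a fixed negative power of $\|x_i\|_\nu$, up to a constant that is $1$ at almost all places. Newton's method then provides radii $\theta_{i,\nu}=c_\nu\|x_i\|_\nu^{-C}\leq1$ with the properties below. Here $c_\nu$ depends only on the place of $K$ under $\nu$, and equals $1$ for almost all of them. On the open polydisc of radius $\theta_{i,\nu}$:
\begin{itemize}
\item $\tau_i$ converges and is $\theta_{i,\nu}^{-1}$-Lipschitz for the chordal metric;
\item $z_{i+1}\circ f\circ\tau_i$ is $\theta_{i,\nu}^{-1}$-Lipschitz, if $i<b$;
\item $\log\|e_i\|_\nu\circ\tau_i$ is constant for finite $\nu$, and varies by at most $1$ for infinite $\nu$.
\end{itemize}

Put $\rho_\nu=t_\nu^{-1}\prod_i\theta_{i,\nu}$, where $t_\nu=t$ if $\nu\mid v$ and $t_\nu=1$ otherwise. As $\log t\leq Cn$ by \eqref{sizes}, we have $\sum_\nu w_\nu\log\rho_\nu^{-1}\leq CH(y)$. The map $\tau_{-a}$ gives a local parametrization $\tau$ of $Y_n$ at $y$. By induction on $i$, the map $\pi_i\circ\tau$ sends the polydisc of radius $\rho_\nu$ into the image under $\tau_i$ of the polydisc of radius $\theta_{i,\nu}/t_\nu$.

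Trivialize $Q$ by $e=e_{-a}^2e_b^2$. Let $m_\nu$ be the variation of $\log\|e\|_\nu\circ\tau$ on the polydisc of radius $\rho_\nu$. Then $\sum w_\nu m_\nu\leq5$: the bundle $2\ov M$ contributes at most $4$, and $t\varphi$ at most $1$. Let $\xi\neq0$ be a Taylor coefficient of order $j$ of $(s/e^r)\circ\tau$. Since $s$ is small, Cauchy's inequality gives
\[
\log|\xi|_\nu\leq j\log\rho_\nu^{-1}-r\log\|e(y)\|_\nu+rm_\nu .
\]
The lemma follows from the product formula.
\end{proof}

We now obtain an inequality that holds for every segment in $U$, with no exceptional set.

\begin{thm}\label{key}
The measures $\mu_{n,v}$ converge weakly to a probability measure $\mu_{f,v}$, and $\dist_v(\mu_{n,v},\mu_{f,v})\leq C\sqrt{\sigma_n}$. For $n,v,\varphi,t$ as in Proposition~\ref{small}, there is an effective $\qq$-divisor $E\sim_\qq 2M$ on $Y_n$, defined over $K$, such that every segment $y\in Y_n(\ov K)$ contained in $U$ satisfies
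\begin{equation}\label{keyineq}
\int\varphi\,d\bigl(\mu_{f,v}-\delta_{\Gamma_{x_0}}\bigr)\leq C\Bigl(\frac{1+h(x_{-a})+h(x_b)+H(y)\mult_yE}{t}+t\sigma_n\Bigr).
\end{equation}
\end{thm}
\begin{proof}
Take a nonzero small section $s$ of some $r\ov Q$, and put $E=\operatorname{div}(s)/r$. We have
\[
h_{\ov Q}(y)=2h(x_{-a})+2h(x_b)+tw_v\int\varphi\,d\bigl(\delta_{\Gamma_{x_0}}-\mu_{n,v}\bigr)+C_0(1+t^2\sigma_n).
\]
So Lemma~\ref{liouville} gives \eqref{keyineq} with $\mu_{n,v}$ in place of $\mu_{f,v}$.

For large $n$ and $n'$, apply this to $(n,\varphi,\lfloor\sigma_n^{-1/2}\rfloor)$ and to $(n',-\varphi,\lfloor\sigma_{n'}^{-1/2}\rfloor)$. By Lemma~\ref{dense}, there is a cycle in $U$ that avoids the images of both divisors under $\pi_0$. Adding the two inequalities at a point of this cycle, we get
\[
\dist_v(\mu_{n,v},\mu_{n',v})\leq C(\sqrt{\sigma_n}+\sqrt{\sigma_{n'}}).
\]
This proves the first assertion. Then \eqref{keyineq} follows, because $\sqrt{\sigma_n}\leq 1/t+t\sigma_n$.
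\end{proof}

\begin{cor}\label{generic}
If $\{x_m\}$ is a generic sequence of periodic points whose cycles lie in $U$, then $\delta_{\Gamma_{x_m}}\to\mu_{f,v}$. For every nonzero section $s$ of a multiple of $L$, the function $\log\|s\|_v$ is $\mu_{f,v}$-integrable. The measure $\mu_{f,v}$ is $f$-invariant.
\end{cor}
\begin{proof}
For fixed $n$ we have $y(x_m)\notin E$ when $m$ is large, so \eqref{keyineq} gives the first assertion. Such sequences exist by Lemma~\ref{dense}. Since $h(x_m)\leq H_0$, the integrals $\int\log\|s\|_v\,d\delta_{\Gamma_{x_m}}$ are bounded below for large $m$. The second assertion follows by upper semicontinuity. In particular $f$ is continuous $\mu_{f,v}$-almost everywhere. Applying the first assertion to $\{f(x_m)\}$ gives the invariance.
\end{proof}

\begin{proof}[Proof of the first inequality of Theorem~A]
By \eqref{sizes}, it suffices to prove
\begin{equation}\label{precise}
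\dist_v(\delta_F,\mu_{f,v})\leq C\sqrt{\xi},\qquad\text{where }\ \xi=\frac{nW_n}{\#F}.
\end{equation}
We may assume $\xi\leq(2N)^{-2}$. Since $\#F\leq V_n$, we have $\xi\geq\sigma$. So $t=\lfloor\sqrt\xi/\sigma\rfloor$ satisfies $1\leq t\leq1/(2N\sigma)$.

Fix a hypersurface section $Z\supset X\setminus U$. Lemma~\ref{bezout}, applied to $\pi_0^*Z$, shows that at most $CW_n$ points of $\Per_n(f)$ lie on $Z$. Hence the points of $F$ whose cycle leaves $U$ form a proportion at most $C\xi$.

At the other points we use \eqref{keyineq}. There $H(y(x))\leq Cn$, and $\sum_x\mult_{y(x)}E\leq2V_n$ by Lemma~\ref{bezout}. The mean of $\delta_{\Gamma_x}$ over $x\in F$ is $\delta_F$. Thus, for $\varphi\in\T_v$,
\[
\int\varphi\,d(\mu_{f,v}-\delta_F)\leq C\Bigl(\xi+\frac{nV_n}{t\,\#F}+t\sigma\Bigr)=C\Bigl(\xi+\frac{\xi}{t\sigma}+t\sigma\Bigr)\leq C\sqrt\xi.\qedhere
\]
\end{proof}

For Theorem~B we locate the points where $E$ has large multiplicity. Put
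\[
D_n=2N\,M\cdot L_0^{N-1}=2N\bigl(\deg_{N-1}(f^a)+\lambda_N^a\deg_1(f^b)\bigr)\leq e^{\kappa\gamma n+o(n)}.
\]

\begin{prop}\label{hyper}
Let $H\geq1$ and $\varphi\in\T_v$. There is a hypersurface $Z\not\supset X$ over $K$, possibly empty and of degree at most $D_n$, such that
\[
\int\varphi\,d\bigl(\mu_{f,v}-\delta_{\Gamma_{x_0}}\bigr)\leq C\sqrt{\sigma_nH}
\]
for all segments $y\in Y_n(\ov K)$ contained in $U$ with $H(y)\leq H$ and $x_0\notin Z$.
\end{prop}
\begin{proof}
We may assume $\sigma H\leq(2N)^{-2}$. Take $t=\lfloor\sqrt{H/\sigma}\rfloor$ in Theorem~\ref{key}. The inequality then holds whenever $\mult_yE\leq1$.

Let $q:X\to\pp^N$ be a finite linear projection over $K$. The divisor $E'=(q\pi_0)_*E$ has degree $D_n/N$. As $\pi_0$ is \'etale at $y$ and $q$ is finite, $\mult_{q(x_0)}E'\geq\mult_yE$. We now use the Skoda--Waldschmidt inequality \cite[\S10.1]{La}: points at which an effective divisor of degree $d$ in $\pp^N$ has multiplicity at least $m$ lie on a hypersurface of degree at most $Nd/m$. So the Galois stable set $\{\mult E'\geq1\}$ lies on a hypersurface over $K$ of degree at most $D_n$. Pull it back by $q$.
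\end{proof}

\begin{proof}[Proof of Theorem~B]
The density is Lemma~\ref{dense}. Given a large $D$, apply Proposition~\ref{hyper} with $n=\lfloor\log D/(\kappa\gamma+\eps')\rfloor$ and $H=(n+1)(1+H_0)$, where $\eps'$ is small. We obtain a hypersurface $Z_D$ of degree at most $D$, depending on $\varphi$, such that
\begin{equation}\label{offZ}
\int\varphi\,d(\mu_{f,v}-\delta_{\Gamma_x})\leq C_\eps D^{-\frac1{2\kappa}+\eps}
\end{equation}
for all periodic points $x\notin Z_D$ whose cycle lies in $U$. For bounded $D$ this is trivial, with $Z_D$ empty. If $D(x)>1$, take $D=D(x)-1$; otherwise there is nothing to prove. We check in Section~7 that $\af^N$ is admissible for a regular automorphism.
\end{proof}

If $h(x)\leq H_0$, the forms of a given degree that vanish on $\Gamma_x$ make up a $K$-subspace of bounded height. There are finitely many such subspaces by Northcott's theorem. This is why genericity is equivalent to $D(x_m)\to\infty$ in Theorem~B.

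\section{The number of periodic points}

The second inequality of Theorem~A follows from the first one and the next proposition. For birational surface maps, a sharper count is in \cite{Li}.

\begin{prop}\label{count}
We have $\#\Per_n(f)=\lambda^ne^{o(n)}$.
\end{prop}

The upper bound is in Lemma~\ref{bezout}. For the lower bound we follow Katok's method \cite{Ka}, with Lemma~\ref{energy} in the role usually played by entropy. Enlarge $K$ so that it has a complex place $v$, and put $\mu=\mu_{f,v}$. In this section constants may also depend on $v$ and on the auxiliary choices, but not on $n$.

\begin{lem}\label{mixing}
The measure $\mu$ is mixing.
\end{lem}
\begin{proof}
We first show that a hypersurface $Z\subset X\times X$ contains the graph of $f^k$ for only finitely many $k$. Suppose the contrary. Choose a cycle in $U$, and a place above a prime $\ell$ at which the derivative of the return map is integral with integral inverse. On a small rescaled polydisc about a point of the cycle, some iterate $f^l$ is the identity modulo $\ell^2$. By \cite[Theorem 1]{Po}, the iterates $f^{lm}(z)$ of such a map depend analytically on $m\in\zz_\ell$. A nonzero analytic function on $\zz_\ell$ has finitely many zeros. So, for some $j$, the hypersurface $Z$ contains the graph of $f^{j+lm}$ for every $m\geq0$.

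The $f^l$-orbit of a very general complex point is then not Zariski dense. By \cite[Theorem 4.1]{AC}, this forces $f^l$ to preserve a nonconstant rational function. The product formula \cite[Theorem 1.1]{DN} now gives $\lambda_i^l=\max(\lambda'_i,\lambda'_{i-1})$, where $\lambda'_0,\dots,\lambda'_{N-1}$ are the relative dynamical degrees. So the largest $\lambda_i$ occurs twice, which is a contradiction.

The map $f\times f$ is cohomologically hyperbolic, with the same $\alpha$ and $\beta$, and $U\times U$ is admissible for it. Its $n$-th approximating measure is $\mu_{n,v}\otimes\mu_{n,v}$, so $\mu_{f\times f,v}=\mu\otimes\mu$. Let $\{x_m\}$ be as in Corollary~\ref{generic}. For fixed $k$, the Galois orbits of $(x_m,f^k(x_m))$ converge to $(\mathrm{id},f^k)_*\mu$. If $m(k)$ grows fast enough, the sequence $(x_{m(k)},f^k(x_{m(k)}))$ is generic in $X\times X$, by the first part of the proof. Corollary~\ref{generic} for $f\times f$ gives $(\mathrm{id},f^k)_*\mu\to\mu\otimes\mu$.
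\end{proof}

Let $\tilde\mu$ be the lift of $\mu$ to $Y_n(\cc)$ by the birational map $\pi_{-a}$. Evaluate the bundle of Lemma~\ref{energy}(1) on a generic sequence of periodic segments in $U$. This gives, for every envelope $u$,
\begin{equation}\label{finite}
\int u\,d\tilde\mu\geq\E(u)-C.
\end{equation}

\subsection{Charts along an orbit}

Let $(\hat X,\hat f,\hat\mu)$ be the natural extension of $(X,f,\mu)$. It is mixing, and its points are complete orbits $\hat x=(x_i)_{i\in\zz}$. The logarithm of the distance to $X\setminus U$ is $\mu$-integrable by Corollary~\ref{generic}, so Pesin theory applies (see \cite[Supplement]{KH}, and \cite{DT} for meromorphic maps). We recall what it provides.

Let $2\chi>0$ be smaller than the modulus of every nonzero Lyapunov exponent. Write $z=(z^u,z^c,z^s)\in\cc^N$ according to the positive, zero and negative exponents. Use the maximum of the three Euclidean norms, with balls $\bb(r)$. For each small $\eps>0$ there are a measurable function $\rho:\hat X\to(0,1]$ with $\rho\circ\hat f^{\pm1}\leq e^\eps\rho$, and a measurable family of holomorphic charts $\Psi_{\hat x}:\bb(1)\to X(\cc)$ centred at $x_0$, such that:
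\begin{itemize}
\item $\Psi_{\hat x}$ is $1$-Lipschitz, its image contains the ball of radius $\rho(\hat x)$ about $x_0$, and its inverse is $\rho(\hat x)^{-1}$-Lipschitz;
\item $x_0$ is at distance at least $2\rho(\hat x)$ from $X\setminus U$;
\item $g_{\hat x}=\Psi_{\hat f\hat x}^{-1}\circ f\circ\Psi_{\hat x}$ maps $\bb(\rho(\hat x))$ into $\bb(1/2)$, and $g_{\hat x}=S+R$, where $S$ is linear and block diagonal, $R(0)=0$, and
\[
\|(S^u)^{-1}\|,\ \|S^s\|\leq e^{-\chi},\qquad\|(S^c)^{\pm1}\|\leq e^\eps,\qquad\|DR(z)\|\leq\eps|z|/\rho(\hat x).
\]
\end{itemize}
Fix $\rho_0>0$ such that $P=\{\rho\geq\rho_0\}$ has positive measure. Write $g_i=S_i+R_i$ for the map at $\hat f^i\hat x$.

Let $\hat x\in P$, let $n$ be large, and let $[i_0,i_1]\subset[-n,n]$ be an interval, containing $0$ if there is a zero exponent. Consider the system
\[
z_{i+1}=g_i(z_i)\quad(i_0\leq i<i_1),\qquad (z^u_{i_1},z^c_0,z^s_{i_0})=e^{-7\eps n}\zeta,\qquad\zeta\in\bb(4).
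\]
Its linear part is inverted by summing each component away from the time at which it is prescribed. In the supremum norm, the inverse has norm at most $(2n+1)e^{\eps n}\leq e^{2\eps n}$. On the ball of radius $e^{-4\eps n}$, the nonlinear part has Lipschitz constant at most $e^{-3\eps n}/\rho_0$. So the contraction principle gives a unique solution in this ball, holomorphic in $\zeta$.

We obtain an injective holomorphic map $\Phi_{\hat x}:\bb(4)\to Y_{i_1-i_0}(\cc)$, centred at $(x_{i_0},\dots,x_{i_1})$, with the following properties.
\begin{itemize}
\item[(a)] $\Phi_{\hat x}(\bb(1))$ contains every segment that stays within $e^{-9\eps n}$ of the centre.
\item[(b)] $\Phi_{\hat x}^*\Omega\leq C\,dd^c\|\zeta\|^2$ on $\bb(3)$, where $\|\cdot\|$ is the Euclidean norm.
\item[(c)] If there is a zero exponent, the point of $\Phi_{\hat x}(\zeta)$ at time $0$ is at distance at least $\rho_0e^{-7\eps n}|\zeta^c|$ from $x_0$.
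\end{itemize}
Properties (a) and (c) follow from the Lipschitz bounds on the charts and from uniqueness. For the curvature of $\ov M$, property (b) is Cauchy's estimate. For fixed $n$, all these maps take values in one compact set of segments. So the term $\eta\ov H$ does not affect (b) once $\eta$ is small.

\begin{lem}\label{nozero}
The measure $\mu$ has no zero Lyapunov exponent.
\end{lem}
\begin{proof}
Choose a small open set $O\subset X(\cc)$ such that $P'=\{\hat x\in P: x_0\in O\}$ has positive measure. Choose $\varphi\in\T_v$ equal to $-c\|z\|^2$, with $c>0$, in a holomorphic coordinate $z$ near $\ov O$. Let $t=\lfloor\sigma_n^{-1/2}\rfloor$, and let $u$ be the envelope of $t\varphi\circ\pi_0$ on $Y_n(\cc)$. By \eqref{finite}, Lemma~\ref{energy}(3) and Theorem~\ref{key}, the nonnegative function $t\varphi\circ\pi_0-u$ has $\tilde\mu$-integral at most $C$. So some $\hat x\in P'$ satisfies $u(\Phi_{\hat x}(0))\geq t\varphi(x_0)-C$, where we use the interval $[-a,b]$.

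Suppose that there is a zero exponent, and take means over the unit circle of a complex line in the $\zeta^c$-space. By (b), the mean of $u\circ\Phi_{\hat x}$ is at least $t\varphi(x_0)-C$. On the other hand, the mean of $\|z\|^2$ equals $\|z(x_0)\|^2$ plus the mean of $\|z-z(x_0)\|^2$. So by (c), the mean of $t\varphi\circ\pi_0\circ\Phi_{\hat x}$ is at most $t\varphi(x_0)-C^{-1}te^{-14\eps n}$. Since $u\leq t\varphi\circ\pi_0$, the numbers $te^{-14\eps n}$ are bounded. This contradicts \eqref{sizes} when $14\eps<\gamma/2$.
\end{proof}

\subsection{Proof of Proposition~\ref{count}}

Shrink $P$, keeping its measure positive, so that the derivatives of $g_{\hat f^{-1}\hat x}$ are bounded for $\hat x\in P$. Shrink it again so that all the maps $\Psi_{\hat x}^{-1}\circ\Psi_{\hat x'}$ with $\hat x,\hat x'\in P$ are sufficiently $C^1$-close to the identity on $\bb(1/2)$. By mixing, $P_n=P\cap\hat f^{-n}P$ has measure at least some $c>0$ for all large $n$.

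Let $\hat x\in P_n$. Replace $g_{n-1}$ by $\Psi_{\hat x}^{-1}\circ\Psi_{\hat f^n\hat x}\circ g_{n-1}$. The new remainder satisfies $|R_{n-1}(0)|\leq\eps\rho_0$ and $\|DR_{n-1}\|\leq2\eps$. Write the cyclic system $z_{i+1}=g_i(z_i)$, $i\in\zz/n$, as
\[
z^s_{i+1}=S_i^sz_i^s+R_i^s(z_i),\qquad z_i^u=(S_i^u)^{-1}\bigl(z^u_{i+1}-R^u_i(z_i)\bigr).
\]
Use the norm $\max_i|z_i|e^{\frac\chi2\min(i,n-i)}$. The right side is defined on the ball of radius $\rho_0$. It has Lipschitz constant at most $e^{\chi/2}(e^{-\chi}+2\eps)$, and it moves $0$ by at most $e^{\chi/2}\eps\rho_0$. For small $\eps$ it therefore has a unique fixed point, which is interior. This gives a point $x'\in\Per_n(f)$ such that $f^i(x')$ is within $e^{-\frac\chi2\min(i,n-i)}$ of $x_i$ for $0\leq i<n$.

Put $k=\lceil20\eps n/\chi\rceil$ and $m=n-2k$. Two elements of $P_n$ that give the same $x'$ stay within $2e^{-10\eps n}$ of each other on $[k,n-k]$. By (a) for this interval, a subset of $Y_m(\cc)$ of $\tilde\mu$-measure at least $c$ is covered by at most $\#\Per_n(f)$ sets $\Phi_{\hat x}(\bb(1))$. Let $\vartheta$ be a continuous function with values in $[0,1]$, equal to $1$ on these sets and supported in the union of the corresponding sets $\Phi_{\hat x}(\bb(2))$.

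For a constant $B\geq1$, let $u$ be the envelope of $-B\vartheta$, so that $-B\leq u\leq0$. By (b) and the Chern--Levine--Nirenberg inequality, each set $\Phi_{\hat x}(\bb(2))$ has $\Omega_u^N$-mass at most $CB^N$. So \eqref{finite} and Lemma~\ref{energy}(2) give
\[
-Bc\geq\int u\,d\tilde\mu\geq-\frac{CB^{N+1}\,\#\Per_n(f)}{V_m}-C.
\]
Taking $B$ large and independent of $n$, we get $\#\Per_n(f)\geq C^{-1}V_m$. Hence
\[
\liminf_{n\to\infty}\frac1n\log\#\Per_n(f)\geq(1-40\eps/\chi)\log\lambda .
\]
Let $\eps\to0$. This proves Proposition~\ref{count} and completes the proof of Theorem~A. \qed

\section{Application to automorphisms, and sharpness}

Let $f$ be a regular polynomial automorphism of $\af^N$, and put $d_\pm=\deg f^{\pm1}\geq2$. By \cite{Si}, the iterates of $f$ are regular, $\lambda=d_+^p=d_-^{N-p}$, and $\deg_j(f^n)=\min(d_+^{jn},d_-^{(N-j)n})$. Hence $\gamma=\frac1N\log\lambda$ and $\kappa=1$, and
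\[
W_n\leq C\lambda^{n(1-1/N)},\qquad\sigma_n\leq Ce^{-\gamma n},\qquad D_n\leq Ce^{\gamma n}.
\]

Regularity of $f^2$ gives $\max(\|f^2(x)\|,\|f^{-2}(x)\|)\geq C^{-1}\|x\|^4$ for large $x\in\cc^N$. So, if $H_\infty$ is the hyperplane at infinity, the divisor $\pi_{-2}^*H_\infty+\pi_2^*H_\infty-3\pi_0^*H_\infty$ is effective. It follows that $\af^N$ is admissible. By Corollary~\ref{generic}, $\mu_{f,v}$ is the measure of \cite{Le}.

Let $\hat h=\hat h^++\hat h^-$ be Kawaguchi's canonical height \cite{Kw}. It satisfies $\hat h^\pm\geq0$, $\hat h^\pm\circ f^{\pm1}=d_\pm\hat h^\pm$ and $h\leq\hat h+C$. We get effective statements for periodic points and for small points.

\begin{cor}
Let $f$ be a regular polynomial automorphism. For all $v\in M_K$, all nonempty Galois stable sets $F\subset\Per_n(f)$ and all $x\in\af^N(\ov K)$,
\begin{align*}
\dist_v(\delta_F,\mu_{f,v})^2&\leq C\,\frac{n\lambda^{n(1-1/N)}}{\#F},\\
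\dist_v(\delta_{\Gamma_x},\mu_{f,v})^2&\leq C\Bigl(\hat h(x)+\frac{\log 2D(x)}{D(x)}\Bigr).
\end{align*}
\end{cor}
\begin{proof}
The first inequality is \eqref{precise}. For the second we may assume that $D(x)$ is large. Choose $n$ with $D_n<D(x)$ and $e^{\gamma n}\asymp D(x)$. The segment with $x_0=x$ has $H(y)\leq C(n+e^{\gamma n}\hat h(x))$. Apply Proposition~\ref{hyper}.
\end{proof}

\begin{proof}[Proof of Theorem~C]
We may assume that $m=\#F$ is large. We claim that a hypersurface section $Z$ of degree $D\leq m^{1/8}$ satisfies
\begin{equation}\label{visits}
\frac{\#(F\cap Z)}{m}\leq C\,\frac{\log 2D}{\log m}.
\end{equation}

Let $Z'$ be an irreducible curve through a point of $F$. The map $f$ is a local isomorphism along $F$, so each strict transform $f^i(Z')$ is a curve, of some degree $d_i\geq1$. We have $d_{i\pm1}\leq Cd_i$, and admissibility gives $d_{i-k}+d_{i+k}\geq3d_i$. If $2k$ divides $l$, it follows that $1\leq d_{l/2}\leq(2/3)^{l/2k}\max(d_0,d_l)$. Hence $Z'$ and $f^l(Z')$ can both lie in $Z$ only if $l\leq l_0$, where $l_0=C\log2D$.

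Choose $l_1\asymp\log m$ such that $\deg_1(f^l)\leq m^{1/4}$ for $l\leq l_1$. For $l_0<l\leq l_1$, the points of $F\cap Z\cap f^{-l}(Z)$ are isolated in $Z\cap f^{-l}(Z)$. By B\'ezout's theorem there are at most $D^2\deg_1(f^l)\leq m^{1/2}$ of them. Remove these points from $F\cap Z$ for all such $l$, and call the rest $G$. An orbit visits $G$ at most $l_0+1$ times in any $l_1$ consecutive steps. Averaging over $F$ gives $\#G/m\leq(l_0+1)/l_1$. This proves \eqref{visits}.

Fix $\varphi\in\T_v$. Use \eqref{offZ} with $\kappa=1$ and $D=2^i$, for $0\leq i\leq i_1=\lfloor\frac18\log_2m\rfloor$. Considering the least $i$ with $x\in Z_{2^i}$, we find
\[
\int\varphi\,d(\mu_{f,v}-\delta_{\Gamma_x})\leq C\Bigl(2^{-i_1/3}+\sum_{i\leq i_1}2^{-i/3}\,\mathbf 1_{Z_{2^i}}(x)\Bigr)\qquad(x\in F).
\]
Average over $F$ and apply \eqref{visits}.
\end{proof}

We end with the examples that show sharpness. In all of them $v$ is archimedean.

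\begin{ex}
Let $E$ be an elliptic curve and let $f$ be multiplication by $2$ on $E^N$. Then $\Lambda=4^{N-1}$, and $\mu_{f,v}$ is the Haar measure. For $m\mid2^n-1$, the set
\[
F=E[m]\times E[2^n-1]^{N-1}\subset\Per_n(f)
\]
is Galois stable and $\#F\asymp m^2\Lambda^n$. Testing against the distance from the first coordinate to $E[m]$ gives
\[
\dist_v(\delta_F,\mu_{f,v})\geq \frac{1}{Cm}\asymp\Bigl(\frac{\Lambda^n}{\#F}\Bigr)^{1/2}.
\]
So in every dimension \eqref{precise} is sharp up to the factor $\sqrt n$, for sizes ranging from $\Lambda^n$ to $\lambda^n$.
\end{ex}

\begin{ex}
Let $f(x,y)=(2x+y,x+y)$ on $E^2$. Then $\gamma=\frac12\log\lambda$ and $\#\Per_n(f)\asymp\lambda^n$. In real dimension $4$, a set of $m$ points is at distance at least $C^{-1}m^{-1/4}$ from the Haar measure. So the rate $e^{-\gamma n/2}$ is optimal for automorphisms as well.
\end{ex}

\begin{ex}
Let $f(x,y)=(y,y^2-c-x)$, where $c$ is a large positive integer. Then $\lambda=2$ and $\Lambda=\sqrt2$. This map is a horseshoe \cite{DeN}: the $2^n$ fixed points of $f^n$ in $\af^2$ are real, and are coded by the signs $(s_i)_{i\in\zz/n}$ of the first coordinates along the orbit. Let $\varphi$ be a Lipschitz function equal to $s_0s_1$ on the horseshoe. Then $\int\varphi\,d\mu_{f,v}=0$.

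Let $n$ be an odd prime. The fixed points of $f^n$ on the line $x=y$ are those with $s_i=s_{1-i}$ for all $i$. They form a Galois stable set of $m=2^{(n+1)/2}\geq\Lambda^n$ points, on which $\varphi=1$. So the threshold $\Lambda$ cannot be lowered even for H\'enon maps.

The cycles of exact period $n$ through these points form a Galois stable invariant set $F$ of $n(m-2)$ points. The mean of $\varphi$ on $F$ is
\[
\frac{m-2n}{n(m-2)}\asymp\frac1{\log\#F}.
\]
So Theorem~C is sharp.
\end{ex}

\end{document}
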